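# The classification of reptile tetrahedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** A shape is a *reptile* if it can be cut into two or more mutually congruent pieces that are similar to the whole. Every triangle is a reptile. The only known reptile tetrahedra are Hill's one-parameter family and two tetrahedra of Sommerville. We prove that there are no others. We make no assumption on the number of pieces or on how they meet, and mirror images are allowed. It follows that every reptile tetrahedron has a right dihedral angle and can be cut into eight congruent pieces similar to itself. This confirms Haverkort's conjecture that no acute tetrahedron is a reptile. In particular, no space-filling curve can be based on reptilings of an acute tetrahedron.

## 1 Introduction

### 1.1 Reptilings, meshes and space-filling curves

**Reptilings.** An *$r$-reptiling* of a figure is a dissection into $r\ge2$ mutually congruent *tiles*, each similar to the figure. Congruence includes reflections. A figure with such a dissection is an *$r$-reptile*. If the tiles may differ in size, one speaks of *gentilings* and *gentiles*.

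Applied recursively, a reptiling gives arbitrarily fine meshes with a single element shape, and a suitable order on the tiles gives a space-filling curve. Bader and Zenger [1] use such a curve to process triangular meshes. Acute elements are desirable in this application. Gottschau, Haverkort and Matzke [5] proved, however, that no face-continuous space-filling curve is based on reptilings of an acute triangle.

**The known reptile tetrahedra.** A *Hill tetrahedron* [9] has vertices $x_0,\dots,x_3$ such that the vectors $e_i=x_i-x_{i-1}$ have equal lengths and equal pairwise angles. For some $\alpha\in(\pi/6,\pi/2)$ its dihedral angles are

- $\alpha$ at $x_0x_1$ and $x_2x_3$, and $\pi-2\alpha$ at $x_1x_2$;
- $\pi/2$ at $x_0x_2$ and $x_1x_3$, and $\pi/3$ at $x_0x_3$.

Every such $\alpha$ is attained, and we denote the tetrahedron by $H(\alpha)$. Two further reptiles are Sommerville's [15] tetrahedra
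$$S=\operatorname{conv}\{(0,0,0),(2,0,0),(1,1,0),(1,1,1)\},$$
$$S'=\operatorname{conv}\{(0,0,0),(2,0,0),(2,2,0),(1,1,1)\}.$$
Both have a right dihedral angle. Liu and Joe [12] found that they are 8-reptiles. In fact $H(\alpha)$, $S$ and $S'$ are $m^3$-reptiles for every $m\ge2$; see [8] and the introduction of [11]. We identify similar tetrahedra.

### 1.2 Reptilings of tetrahedra: our results

**Problem statement.** The study of curves in [5] starts from the known list of $r$-reptile triangles. In three dimensions this list has been missing. Haverkort [7] describes the characterization of reptile tetrahedra as a long-standing open problem.

**What was known?** Hertel [8] conjectured that only Hill tetrahedra are reptiles, but $S$ and $S'$ refute this. Matoušek and Safernová [13] proved that $r$-reptile tetrahedra exist only if $r$ is a cube, and Kynčl and Patáková [11] simplified the proof. These results do not restrict the shape when $r$ is a cube. Haverkort [7] proved that no acute tetrahedron is an $r$-reptile with $r<27$, and conjectured the same for all $r$.

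Every reptile tiles space, but the space-filling tetrahedra have not been classified either. See Goldberg [4] for the known families, and Chentouf and Sun [2] for the tetrahedra whose dihedral angles are rational multiples of $\pi$.

**Which tetrahedra are reptiles?** The known list is complete.

**Theorem 1.** *A tetrahedron is a reptile if and only if it is a Hill tetrahedron, $S$, or $S'$.*

With [13], it follows that a tetrahedron is an $r$-reptile exactly if it is in this list and $r>1$ is a cube.

**Can a space-filling curve be based on an acute tetrahedron?** Inspecting the list, we obtain Haverkort's conjecture and a three-dimensional counterpart of the main result of [5].

**Theorem 2.** *Every reptile tetrahedron has a right dihedral angle. Hence no acute tetrahedron is a reptile, and no space-filling curve, face-continuous or not, is based on reptilings of an acute tetrahedron.*

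**Why is the number of tiles irrelevant?** In a tetrahedron, the smallest solid angle lies opposite the face of smallest *perimeter*. So in any reptiling the sharpest corner holds a single tile $T_1$, and the inner face of $T_1$ is covered by a single tile $T_2$. The edges of that face run all the way across faces of the large tetrahedron. The tiles around them must therefore fit exactly, both in angle and in length. Together with the minimality of the corner, this leaves very few candidates. We eliminate the unwanted ones by the Dehn invariant or by examining a second corner.

**Contents of this article.** Section 2 sets up the tools. Section 3 treats the case in which $T_1\cup T_2$ is not a tetrahedron. Sections 4 and 5 treat the case in which it is, and complete the proof of Theorem 1. Section 6 lists open problems.

## 2 Preliminaries

### 2.1 Notation

Let $T$ be a tetrahedron of volume $V$ with vertices $v_0,\dots,v_3$, which we usually name by their indices. The face opposite vertex $i$ is $F_i$, with area $A_i$ and perimeter $P_i$. For $\{i,j,k\}=\{1,2,3\}$, the edge $0i$ has length $p_i$ and dihedral angle $a_i$. The opposite edge $jk$ has length $q_i$ and dihedral angle $b_i$.

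| edge | 01 | 02 | 03 | 23 | 13 | 12 |
|---|---|---|---|---|---|---|
| length | $p_1$ | $p_2$ | $p_3$ | $q_1$ | $q_2$ | $q_3$ |
| angle | $a_1$ | $a_2$ | $a_3$ | $b_1$ | $b_2$ | $b_3$ |

The dihedral angles determine $T$ up to similarity. If an edge has length $\ell$, angle $\theta$, and adjacent faces of areas $A,A'$, then
$$\sin\theta=\frac{3V\ell}{2AA'}.\tag{1}$$

The directions into $T$ at vertex $i$ form a spherical triangle $\Delta_i$. Its angles are dihedral angles of $T$, and its sides are face angles of $T$. Its area $\Omega_i$, the solid angle, is its angle sum minus $\pi$.

Three numbers in $(0,\pi)$ are the angles of a spherical triangle exactly if $\theta+\theta'+\theta''>\pi$ and $\theta'+\theta''<\pi+\theta$ in every order. If $\varphi$ is the side opposite $\theta$, the *cosine rule* reads
$$\cos\theta=-\cos\theta'\cos\theta''+\sin\theta'\sin\theta''\cos\varphi .$$

We call an angle $\theta$ *rational* if $\theta\in\mathbb Q\pi$. In that case $2\cos\theta$ and $2\sin\theta$ are algebraic integers with all conjugates in $[-2,2]$.

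The *Dehn invariant* is the sum $D=\sum\ell\otimes\theta\in\mathbb R\otimes_{\mathbb Q}(\mathbb R/\mathbb Q\pi)$ over the edges. It is additive under dissection. An $r$-reptile therefore satisfies $r^{1/3}D=rD$, which gives the well-known condition $D=0$ (compare [13]).

### 2.2 The sharpest corner

The connection between solid angles and perimeters is not new. To our knowledge the equality case of the next lemma is due to Hajja [6], and Rudenko [14] proved a much more general projective relation. We give a direct proof of what we need. Put $s_i=\sin(\Omega_i/2)$.

**Lemma 1.** *The numbers $\Omega_i-\Omega_j$, $P_i-P_j$ and $s_i/P_i-s_j/P_j$ have the same sign.*

*Proof.* Euler's formula for a solid angle [3] gives $\cot(\Omega_0/2)=N_0/(6V)$, where
$$N_0=p_1p_2p_3+\sum_{i=1}^3p_i\,(v_j-v_0)\cdot(v_k-v_0).$$
Equivalently, $2N_0=(p_1+p_2)(p_2+p_3)(p_3+p_1)-\sum p_iq_i^2$. Exchanging vertices 0 and 1 exchanges $p_2$ with $q_3$ and $p_3$ with $q_2$. Subtracting the two expressions, we find
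$$2(N_0-N_1)=(P_1-P_0)P_2P_3.\tag{2}$$
This compares the first two signs.

Expanding the Gram determinant gives $4(N_0^2+36V^2)=P_1P_2P_3\prod_i(p_j+p_k-q_i)$. Up to a factor common to all vertices, $(P_0/s_0)^2$ is therefore the product of the positive numbers
$$P_0(p_2+p_3-q_1)\qquad\text{and}\qquad(p_1+p_3-q_2)(p_1+p_2-q_3).$$
Exchanging 0 and 1 lowers these by $2q_1(P_1-P_0)$ and $2p_1(P_1-P_0)$, respectively. This gives the third sign. ∎

**From now on, vertex 0 has the smallest solid angle.** Equivalently, $F_0$ has the smallest perimeter.

**Lemma 2.** *For $\{i,j,k\}=\{1,2,3\}$ the following hold.*

*(i) $p_j+p_k\ge q_j+q_k$ and $a_j+a_k\le b_j+b_k$. In particular, $b_1+b_2+b_3>\pi$.*

*(ii) $p_i>q_i/2$.*

*(iii) If $p_i\le q_i$, then $a_i\ge b_i$.*

*(iv) If $b_1\le b_2$, $b_1+2b_2\le\pi$ and $b_3\le\pi/2$, then $b_1=b_2=\pi/3$ and $T=H(\pi/3)$.*

*Proof.* (i) The two inequalities say $P_i\ge P_0$ and $\Omega_i\ge\Omega_0$. Summing the second gives $\sum b_i\ge\sum a_i>\pi$.

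(ii) Take $i=1$. By (i), $2p_1+p_2+p_3\ge2q_1+q_2+q_3$. Now use $p_2<p_1+q_3$ and $p_3<p_1+q_2$.

(iii) Take $i=1$. Since $P_0+P_1-P_2-P_3=2(q_1-p_1)\ge0$, we have $P_1-P_3\ge P_2-P_0\ge0$ and $P_1\ge P_2$. By (2) and Lemma 1,
$$12V\sin\tfrac{\Omega_1-\Omega_3}2=(P_1-P_3)P_0P_2s_1s_3\ \ge\ (P_2-P_0)P_1P_3s_0s_2=12V\sin\tfrac{\Omega_2-\Omega_0}2 .$$
The tetrahedra $T$ and $T+v_2-v_1$ lie in a common wedge and do not overlap. So $\Omega_1+\Omega_2<2\pi$, and hence $\Omega_2<\pi$. It follows that $\Omega_1-\Omega_3\ge\Omega_2-\Omega_0$, which is the same as $a_1\ge b_1$.

(iv) All $b_i$ are at most $\pi/2$ and their sum exceeds $\pi$. So $\mathbf b=(b_1,b_2,b_3)$ is the angle triple of a spherical triangle. The same holds for every triple $(\theta_1,\theta_2,\theta_3)$ on the segment from $\mathbf a=(a_1,a_2,a_3)$ to $\mathbf b$. Such triples satisfy $\sin\theta_i<\sin\theta_j+\sin\theta_k$, because these are the sines of the angles between three non-coplanar lines.

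By (i), $\mathbf b-\mathbf a$ is a non-negative combination of $(-1,1,1)$, $(1,-1,1)$ and $(1,1,-1)$. Differentiating along the segment gives $\sum\cos b_i\le\sum\cos a_i$, with equality only if $\mathbf a=\mathbf b$. The sum of the four outer unit normals of $T$ has squared length $4-2\sum\cos a_i-2\sum\cos b_i$. Hence $\sum\cos b_i\le1$.

On the other hand, $\sigma=\sin(b_1/2)\le\frac12$, so $\cos b_1+\cos b_2\ge1-2\sigma^2+\sigma\ge1$. Thus equality holds throughout, and $\mathbf a=\mathbf b=(\pi/3,\pi/3,\pi/2)$. ∎

The next lemma recognizes Hill tetrahedra.

**Lemma 3.** *Let $x_0x_1x_2x_3$ be a tetrahedron in which the vectors $e_i=x_i-x_{i-1}$ have equal lengths, and let $\theta_i$ be the dihedral angle at $x_{i-1}x_i$. If $e_1\cdot e_3\ge\max(e_1\cdot e_2,\,e_2\cdot e_3)$, then $\theta_1+\theta_2+\theta_3\ge\pi$. Equality holds only if the three inner products are equal.*

*Proof.* Consider the spherical triangle with vertices in the directions $e_1,e_2,e_3$. Its angle at $e_2$ is $\pi-\theta_2$, and the arc from $e_2$ to $s=e_1+e_2+e_3$ splits this angle in two.

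For $i=1,3$, the triangle $e_ie_2s$ has angle $\theta_i$ at $e_i$. By hypothesis $s\cdot e_i\ge s\cdot e_2$. So its angle at $e_2$ is at most $\theta_i$, with equality only if $s\cdot e_i=s\cdot e_2$. Add the two inequalities. ∎

### 2.3 Sections, chords and gaps

Now let $T$ be a reptile. Fix a tiling by congruent copies of $T$ of a similar *master* tetrahedron $\hat T$. By iterating the reptiling, we may assume that every edge of $\hat T$ is more than twice as long as the diameter of $T$.

Consider a face $F$ of a tile $T'$ whose vertices lie in the interiors of the three edges at one master vertex. If $T'$ lies on the same side of $F$ as that vertex, we call $F$ a *section*. The plane of a section meets $\hat T$ only in $F$, so it cuts no tile. Hence $F$ is dissected into faces of the tiles beyond it. Adapting a term from [5], we call $F$ *capped* if there are at least two such faces.

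**Lemma 4.** *If a section $F$ of $T'$ is not capped, then the tile beyond $F$ is the image of $T'$ under an isometry that maps $F$ to itself. This isometry is the reflection in the plane of $F$, or a half-turn about a symmetry axis of $F$, or, for equilateral $F$, a rotary reflection that permutes the sides cyclically.*

*Proof.* It suffices to show that congruent faces of $T$ are exchanged by a symmetry of $T$. If, for example, $F_0$ and $F_1$ are congruent, then $\{p_2,p_3\}=\{q_2,q_3\}$. So one of the permutations $(01)$ and $(01)(23)$ preserves all edge lengths. ∎

The sides of a section are called *chords*. A chord $e$ is the intersection of the plane of the section with a master face. So any tile that meets $e$ in a segment does so in a whole edge of its own. Assign to each such tile the rectangle given by this edge and by the range of angles that the tile occupies around $e$. These rectangles tile $e\times[0,\pi]$.

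Suppose we know the first few tiles around $e$, starting on the side of the master vertex, and each has all of $e$ as an edge. The remaining angle is the *gap* at $e$. An edge of $T$ *occurs* in the gap if some congruence from $T$ onto one of the remaining tiles maps it into $e$. Following a generic line through a rectangle in either direction, we obtain the following.

**Observation 1.** *Every occurring edge belongs to a **row**, a list of occurring edges whose angles add up to the gap. It also belongs to a **column**, a list of occurring edges whose lengths add up to $|e|$. In particular, if all occurring edges are longer than $|e|/2$, then they all have length $|e|$.*

Angle sums around an edge are a standard tool [2, 13]. The extra information at a chord is that the lengths are constrained at the scale of a single tile.

**Observation 2.** *Suppose that $b_2>\pi/2$, that $q_2\notin\{p_1,p_3\}$, and that $\Delta_2$ cannot be tiled by one or more copies of the other $\Delta_i$. Then $F_2$ can be cut into two or more copies of faces of $T$.*

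*Proof.* Master vertex 2 holds a single tile, whose face $F_2$ is a section. If this section were not capped, Lemma 4 would place two angles $b_2$ at the chord 13. ∎

A master vertex of smallest solid angle cannot be shared by two tiles. Let $T_1$ be the tile there. We identify $T_1$ with $T$, labelled so that its vertex 0 is at the master vertex. Then $F_0$ is a section. A triangle properly contained in $F_0$ has perimeter less than $P_0$, so by Lemma 1 **this section is not capped**. Let $T_2$ be the tile beyond it, and let $0'$ be the fourth vertex of $T_2$.

## 3 If the first two tiles do not form a tetrahedron, they are Hill tetrahedra

The tiles $T_1$ and $T_2$ leave a gap at each of the chords 23, 13 and 12. If two of these gaps vanish, then $T_1\cup T_2$ is a tetrahedron. In this section we prove:

**Theorem 3.** *If at most one of the three gaps vanishes, then $T$ is a Hill tetrahedron.*

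We take the three cases of Lemma 4 in turn.

### 3.1 The second tile is a mirror image

The gaps are $g_i=\pi-2b_i\ge0$. The smallest dihedral angle $\theta_{\min}$ is $a_i$ or $b_i$ for some $i$. In both cases $\theta_{\min}+b_j+b_k>\pi$, that is, $g_j+g_k<2\theta_{\min}$. A positive gap is at least $\theta_{\min}$, so one gap vanishes. We may thus assume $b_1\le b_2<b_3=\pi/2$. By Lemma 2(iv) we may also assume $g_2<b_1$.

Consider the gap $g_2$. No edge of $F_0$ occurs in it. Edge 02 does not occur, by Lemma 2(iii). Edge 03 does not occur, because $0<\Omega_3=a_3-(g_1+g_2)/2$. So only 01 occurs. Since $0<\Omega_1=a_1-g_2/2$, we get
$$g_2=a_1=:\theta,\qquad q_2=mp_1\quad\text{for an integer } m\ge1.$$
From $\theta<b_1\le b_2=(\pi-\theta)/2$ we get $\theta<\pi/3$. Lemma 2(iii) gives $p_1>q_1$. The cosine rule in $\Delta_1$ gives
$$\cos\angle012=\frac1{2\cos(\theta/2)}>\frac12,\qquad \cos\angle013=\frac{\cos\theta}{1+\cos\theta}\in\Big(\frac13,\frac12\Big).$$

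Suppose $m\ge2$. Lemma 2(i) gives $p_2>p_1$. Since $\angle012<\pi/3$, the side $p_2$ is not a longest side of $F_3$, so $q_3>p_2$. Lemma 2(i) now gives $p_3>q_2$. But then $\cos\angle013<p_1/(2q_2)\le\frac14$, a contradiction. Hence $p_1=q_2$, and $p_3>p_1$ because $\angle013>\pi/3$.

Next consider the gap $g_1$. The edges 01 and 03 are too long to occur. If 02 occurs, then $p_2\le q_1<q_2$, so $a_2\ge b_2$. Thus every occurring angle is at least $b_1$, and therefore $b_1\le\pi/3$.

Place $H(b_2)$ with $x_1,x_2,x_3$ at the vertices $0,1,3$ and with $x_0$ on the ray from 1 through 2. This is possible because its dihedral angles at $x_2$ are those of $T$ at vertex 1. Its solid angles at $x_1$ and $x_2$ are equal. Since $\Omega_0\le\Omega_1$, vertex 2 lies on the segment from 1 to $x_0$.

Let $O$ be the foot of the altitude from vertex 0. It lies on the edge 12. Then $\cot b_1$ equals $\sin\angle O32$ times a factor that does not depend on the position of vertex 2. Moreover,
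$$\angle O32\le\angle O3x_0<\angle x_2x_3x_0<\pi/2.$$
Hence $b_1\ge\pi/3$, with equality only if vertex 2 is $x_0$. So $T=H(b_2)$.

### 3.2 The second tile is obtained by a half-turn

Let the half-turn exchange vertices 1 and 2, so that $q_1=q_2=:q$. If $b_1=b_2$, then $T$ is mirror-symmetric and Section 3.1 applies. So assume $b_1<b_2$. Then the foot of the altitude from 0 is nearer to 1 than to 2, and $p_1<p_2$.

The gap at the chord 12 is $\pi-2b_3\ge0$. The gap at each of the other two chords is $g=\pi-b_1-b_2>0$.

**Step 1: the edges that occur in $g$.** We have $a_3>g$ because $\Omega_3>0$. Lemma 2(i) gives $b_3>g$ and $p_2>q$. Lemma 2(iv) gives $b_2>g$. So only 01 and 23 can occur, and by Lemma 2(ii) every occurring edge has length $q$.

Suppose 01 occurs, and consider the path $0,1,3,2$. The condition $b_3\le\pi/2$ says $e_1\cdot e_3\ge e_1\cdot e_2$. Lemma 2(i) gives $p_3\ge q_3$, which says $e_1\cdot e_2\ge e_2\cdot e_3$. Since $a_1+b_2+b_1\le\pi$, Lemma 3 shows that $T$ is a Hill tetrahedron.

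We may therefore assume that only 23 occurs. Write $\beta=b_1$, $a=a_3$ and $n=\cos\angle123$. Then $g$ is a multiple of $\beta$, and the existence of $\Delta_3$ gives $g<a<g+2\beta$. The cosine rules in $\Delta_3$, $\Delta_1$ and $\Delta_2$ give
$$2n^2\sin\beta\sin(\beta+g)=\cos g-\cos a,\tag{3}$$
$$\begin{aligned}\cos a_1&=\cos(\beta+g)\cos b_3+n\sin(\beta+g)\sin b_3,\\ \cos a_2&=-\cos\beta\cos b_3+n\sin\beta\sin b_3.\end{aligned}\tag{4}$$
By Lemma 2(i), $a_1\le b_3-(a-\beta)$. Taking cosines, we obtain
$$0\le\cot b_3\,\big(\cos(a-\beta)-\cos(\beta+g)\big)\le n\sin(\beta+g)-\sin(a-\beta).\tag{5}$$

**Step 2: $g=\beta$.** Suppose $g\ge2\beta$. Put $\varepsilon=(g+2\beta-a)/2\in(0,\beta)$ and $\delta=\beta+g-\varepsilon$. By (3) and (5),
$$\begin{aligned}0&\ge2\sin\beta\sin^2(a-\beta)-(\cos g-\cos a)\sin(\beta+g)\\&=2\sin\varepsilon\,\big[\sin(\delta+\varepsilon)\sin(\delta+\beta)-2\sin\beta\cos\varepsilon\sin2\delta\big].\end{aligned}$$
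We have $\delta+\beta<2g<\pi$, so the bracket is positive if $\delta\ge\pi/2$. If $\delta<\pi/2$, the bracket has the sign of
$$(\tan\delta+\tan\varepsilon)(\tan\delta+\tan\beta)-4\tan\beta\tan\delta .$$
This exceeds $\tan\delta\,(\tan\delta+\tan\varepsilon-3\tan\beta)$. Since $\delta+\varepsilon\ge3\beta$, convexity gives $\tan\delta+\tan\varepsilon>2\tan\frac\delta2+\tan\varepsilon\ge3\tan\beta$. So the bracket is positive here too, a contradiction.

Thus $g=\beta$ and $b_2=\pi-2\beta$, with $\beta<\pi/3$ and $\beta<a<3\beta$. Put $\rho=n\sin\beta$. Then (3) becomes $4\rho^2\cos\beta=\cos\beta-\cos a$.

**Step 3: either $T=H(\beta)$, or $a<\pi/2$ and $\Omega_2>\beta-a/3$.** The right side of (5) is $2\rho\cos\beta-\sin(a-\beta)$, and
$$(2\rho\cos\beta)^2-\sin^2(a-\beta)=2\cos a\,\sin\tfrac{a-\beta}2\sin\tfrac{3\beta-a}2 .$$
So $a\le\pi/2$. Divide this identity by $2\rho\cos\beta+\sin(a-\beta)\ge2\sin(a-\beta)$ and insert the result in (5). This gives
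$$0\le\cot b_3\le\frac{\cos a}{2(\sin a+\sin\beta)}.\tag{6}$$
If $a=\pi/2$, then $b_3=\pi/2$ and $\rho=\frac12$. Now (4) gives $a_1=\beta$ and $a_2=\pi/3$, so $T=H(\beta)$.

Assume $a<\pi/2$ from now on, and put $\omega=a/3<\beta$. From $\cos a=\cos\omega\,(1-4\sin^2\omega)$ we get
$$\sin^2\omega-\rho^2=\frac{\cos a\,(\cos\omega-\cos\beta)}{4\cos\beta\cos\omega}>0 .$$
Divide by $\sin\omega+\rho<2\sin\omega$, and note that
$$4\cos\beta\sin2\omega<4\cos\omega\sin2\omega=2(\sin a+\sin\omega)<2(\sin a+\sin\beta).$$
With (6) this gives $\sin\omega-\rho>\cot b_3\,(\cos\omega-\cos\beta)$. By (4), this means $\cos a_2<-\cos(b_3+\omega)$. Hence $\Omega_2=a_2+\beta+b_3-\pi>\beta-\omega$.

**Step 4: $\Omega_2+\Omega_3>\beta$.** Put $t=\Omega_3=a-\beta$. If $a\ge3\beta/2$, the claim follows from Step 3. So let $a<3\beta/2$, and suppose the claim fails.

Move vertex 0 away from vertex 3 along the line 03. This keeps $F_0$ and $\Delta_3$ fixed, decreases $\Omega_0$, and increases $\Omega_2$ towards $2\beta-t$. We thus reach a tetrahedron with $\Omega_2+\Omega_3=\beta$ and $\Omega_0\le\Omega_3$. Its angles satisfy $a_2=\pi-b_3-t$ and $a_1\le b_3-(\beta-t)$. The formulas (4) still apply, and give
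$$\cot b_3\,(\cos t-\cos\beta)=\sin t-\rho,$$
$$\cot b_3\,\big(\cos(\beta-t)-\cos2\beta\big)\le2\rho\cos\beta-\sin(\beta-t).$$
Eliminating $\cot b_3$, we find
$$n\,\big(2\sin2\beta\cot\tfrac a2-1-2\cos2\beta\big)\ge1.\tag{7}$$

Substitute $\kappa=2\cos\beta\in(1,2)$, $\tan\frac a2=(1+y)\tan\frac\beta2$, and $Z=y(2+y)$. Since $\tan\frac{3\beta}4/\tan\frac\beta2$ increases to $\sqrt3$ at $\beta=\pi/3$, we have $0<y<1$ and $Z<2$. Equation (3) becomes $1/n^2=\kappa(4/Z+2-\kappa)$. With $\mu=2-(\kappa+1)y$, inequality (7) becomes $3+(\kappa-1)\mu\ge(1+y)/n$. Squaring, and using $4/Z+Z\ge4$, we get
$$\big(3+(\kappa-1)\mu\big)^2\ge\kappa(6-\kappa)+\frac{4\kappa}Z+\kappa(2-\kappa)Z\ge9+(\kappa-1)\Big(9-5\kappa+\frac{4\kappa}Z\Big).$$
Therefore $\mu\,(6+(\kappa-1)\mu)\ge9-5\kappa+4\kappa/Z>0$. The second factor on the left is positive, so $0<\mu<2(1-y)$. Hence
$$12-6(\kappa+1)y+4(\kappa-1)(1-y)^2\ \ge\ 9-5\kappa+4\kappa/Z .$$
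Both sides are affine in $\kappa$, so this also holds for $\kappa=1$ or for $\kappa=2$. That is, $(2-3y)Z\ge1$ or $(17-26y+4y^2)Z\ge8$.

The first is false because $Z<3y$ and $y(2-3y)\le\frac13$. The second is false because its left side equals $y(34-35y-18y^2+4y^3)\le y(35-42y)<8$. This proves Step 4.

**Step 5: the tiles at vertex 1.** This point lies on a master edge with angle $a_1$. So $T_1$ and $T_2$ leave the solid angle $R=2a_1-\Omega_1-\Omega_2$ there. By Steps 3 and 4,
$$R-\Omega_2-\Omega_0=3(\beta-\omega-\Omega_2)<0,\qquad R-\Omega_3-\Omega_0=2(\beta-\Omega_2-\Omega_3)<0 .$$
The tile in the gap at the chord 13 covers a copy of $\Delta_2$ or $\Delta_3$ at this point. Less than $\Omega_0$ remains, so no further tile fits. This tile cannot have an edge along the chord 12 as well, since it would then overlap $T_1$ or $T_2$. Hence $b_3=\pi/2$.

The region left by $T_1$ and $T_2$ is now a spherical triangle with angles $\beta$, $a_1$ and $\pi-a_2$. By (4), $\cos a_1=2\rho\cos\beta>0$ and $\cos a_2=\rho>0$. So this triangle has no right angle and must be $\Delta_3$. This gives $a_1=a$ and $a_2=2\beta$. Then (3) gives $4\rho^2+2\rho=1$, so
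$$\mathbf a=(60^\circ,72^\circ,60^\circ),\qquad\mathbf b=(36^\circ,108^\circ,90^\circ).$$

This is one of the sporadic tetrahedra with rational angles [10]. Its solid angles are $(\Omega_0,\Omega_1,\Omega_2,\Omega_3)=(12^\circ,78^\circ,18^\circ,24^\circ)$. For $q=1$ it has $(p_1,p_2,p_3)\approx(0.91,1.62,1.47)$, and $A_0=A_2$. So $\Delta_2$ cannot be tiled by the other $\Delta_i$. Nor can $F_2$ be cut into faces: $F_1$ and $F_3$ contain the long edge 02, and $F_0$ has too large an area. This contradicts Observation 2.

### 3.3 The second tile is obtained by a rotary reflection

Let $F_0$ be equilateral with side 1. If two of the $b_i$ are equal, then $T$ is mirror-symmetric and $T_2$ is also obtained by a half-turn. So assume $b_1<b_2<b_3$. We derive a contradiction.

The gaps are the three numbers $\pi-b_i-b_j$. By Lemma 2(ii) and (iii), every occurring edge has length 1 and angle at least $b_1$. Since $\pi-b_2-b_3<b_1$, this gap vanishes. The gap $\pi-b_1-b_3$ then equals $b_2-b_1$, so $2b_1\le b_2<\pi/2$.

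Put $t=\tan b_1<1$. As $\cot b_2+\cot b_3=0$, the foot of the altitude from 0 lies on the parallel to 23 through vertex 1. The altitude has length $\sqrt3\,t/2$. The foot is at distance $d=t\cot b_2\le(1-t^2)/2$ from vertex 1. Thus
$$p_1^2\le\tfrac14(1+t^2+t^4)<1,\qquad\min(p_2,p_3)^2=(\tfrac12-d)^2+\tfrac34+\tfrac34t^2\le1+\tfrac34t^2 .$$
By Lemma 2(i), $p_2,p_3>1$. So only edges of $F_0$ occur.

Hence $b_2-b_1$ is a multiple of $b_1$, and the gap $\pi-b_1-b_2<b_3$ is a sum of angles $b_1$ and $b_2$. Therefore $\pi/b_1$ is an integer, and $b_1\le\pi/5$. Now $p_1<0.68$ and $\min(p_2,p_3)<1.19$, contrary to Lemma 2(i).

This completes the proof of Theorem 3.

## 4 If the first two tiles form a tetrahedron, the third is a mirror image

Now suppose that the gaps at the chords 13 and 23 vanish. Then vertex 3 is the midpoint of $00'$. The face $F'=0'12$ of $T_2$, a copy of $F_3$, is again a section. After scaling, we have coordinates
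$$v_3=(0,0,0),\quad v_1=(c_1,0,1),\quad v_2=(-c_2,0,1),\quad v_0=(w,h,0),$$
with $h>0$ and $q_3=c_1+c_2$. Write $b=b_3$. A direct computation gives
$$\tan b=h,\quad A_0=A_3\cos b,\quad\cot a_1=\frac{h^2c_1+w}{hp_1},\quad\cot a_2=\frac{h^2c_2-w}{hp_2}.\tag{8}$$
There are two types, according to how $T_2$ is obtained from $T_1$.

*Reflection type.* Here $w=0$ and $b_1=b_2=\pi/2$. Writing $c_j=\tan\eta_j$, we have
$$a_3=\eta_1+\eta_2,\qquad\cos a_j=\sin b\sin\eta_j\quad(j=1,2).\tag{9}$$

*Half-turn type.* Here $c_1=c_2=c$, $w>0$, $q_1=q_2=q=\sqrt{1+c^2}$, $p_1<p_2$ and $b_2=\pi-b_1>\pi/2$. Put $N=2A_1=2A_2=\sqrt{p_3^2+h^2c^2}$. Then, for $j=1,2$,
$$\begin{gathered}\sin a_j=\frac{p_j\sin b}N,\qquad\sin b_1=\frac{hq}N,\qquad\cot b_1=\frac w{hq},\\ \tan\frac{a_3}2=\frac{hc}{p_3},\qquad\cos a_1+\cos a_2=2\sin b\sin\frac{a_3}2.\end{gathered}\tag{10}$$

In both types the edges 13 and 23 together contribute nothing to the Dehn invariant. So
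$$p_1\otimes a_1+p_2\otimes a_2+p_3\otimes a_3+q_3\otimes b=0.\tag{11}$$

Throughout this section, "occurs" refers to the gap $g=\pi-2b>0$ at the chord 12, unless another chord is named. We prove:

**Theorem 4.** *Unless $T$ is $S$ or $S'$, the section $F'$ is not capped, the edges 01 and 02 do not occur, and the tile $T_3$ beyond $F'$ is the mirror image of $T_2$.*

The last assertion follows from the other two. Indeed, the isometry of Lemma 4 must then preserve the side 12. If it is a half-turn, then $p_1=p_2$, so $T$ is mirror-symmetric and $T_3$ is the mirror image as well.

**Observation 3.** *Every occurring edge has length $q_3$.*

*Proof.* We have $p_3>q_3/2$ by Lemma 2(ii). In the reflection type $p_1,p_2>p_3$. If 13 or 23 occurs there, then $b\le\pi/4$, so $q_1,q_2\ge1\ge p_3$. In the half-turn type $q>c$. Also $p_1\ge q+q_3-p_3>q_3-p_1$, so $p_2>p_1>q_3/2$. Now apply Observation 1. ∎

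So the tile next to $T_2$ at the chord 12 has a face $G\subseteq F'$ with 12 as a side. Also, if 03 occurs, then $a_3\ge b$ by Lemma 2(iii).

### 4.1 The reflection type

**Case 1: edge 01 or 02 occurs.** By symmetry, let it be 01. Then $p_1=q_3$, and Lemma 2(i) gives $p_3\ge q_1$. So $q_3$ is the longest side of $F_0$, and $a_1$ is acute. By (1),
$$\sin a_1/\sin b=A_0/A_2\le q_1/p_3\le1 .$$
The only other edges of length $q_3$ are 12 and possibly 02, and in the latter case $a_2=a_1$. So all occurring angles are at least $a_1$. Since $0<\Omega_1=a_1-g/2$, we get $g=a_1=:\theta$. From $a_1\le b$ we get $\theta\le\pi/3$.

Rescale so that $q_3=1$, and put $t=\tan(\theta/2)$. Solving $\Delta_1$ gives $\cos\angle013=1/(2\cos\frac\theta2)$ and $\cos\angle213=\cos\theta/\cos\frac\theta2$. Hence
$$4q_2^2=1+t^2,\qquad4q_1^2=1+5t^2,\qquad p_2=2q_2 .$$
For $\theta=\pi/3$ this is $S$.

For $\theta<\pi/3$ we have $q_1^2+q_2^2<1$, so $a_3$ is obtuse. Also $P_2<P_1$, so $\Omega_2<\Omega_1=\theta/2<a_3=\Omega_3$. The sides of $\Delta_0$ are $\angle103=\arcsin q_2<\pi/4$, the larger angle $\angle203$, and $\angle102=\pi/2-\angle103$. The side $\angle123=\arcsin(q_2\sin a_3)$ of $\Delta_2$ is shorter than all three.

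So $\Delta_2$ cannot be tiled by the other $\Delta_i$, and $F_2$ is a section at master vertex 2. At its chord 03 the gap is $\pi-a_3<\pi/2$. But only 03, 13 and 23 are short enough to occur there, and their angles are at least $\pi/2$. This is a contradiction.

**Case 2: neither 01 nor 02 occurs.** Then all occurring angles are at least $b$, so $b\le\pi/3$ and $A_0\ge A_3/2$. Suppose $F'$ is capped, and number the vertices so that $q_1\le q_2$. We show that $T=S$.

Put $\sigma=\sin b$. We claim that $A_1/A_3=\sigma q_1/q_3$ exceeds $\frac13$. Since $q_1\ge1$, Lemma 2(i) gives $q_2+q_3\le p_2+p_3\le q_1(\sec b+\tan b)$. If $q_3\ge3\sigma q_1$, then $q_2\ge\max(q_1,q_3-q_1)$ yields
$$\sqrt{(1+\sigma)/(1-\sigma)}\ \ge\ \max(1+3\sigma,\ 6\sigma-1).$$
For $\sigma\le0.8$ this fails, as $(1+3\sigma)^2(1-\sigma)-(1+\sigma)=\sigma(4+3\sigma-9\sigma^2)>0$. For $\sigma\ge0.8$ it fails because the left side is at most $2+\sqrt3<3.8$. This proves the claim.

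So $F'$ consists of exactly two pieces, $G$ and $G'$. They are separated by a segment from vertex 1 or 2 to a point $X$ of the opposite side, which we call the *split side*. The side of $G$ opposite $X$ has length $q_3$, and that of $G'$ has length $p_1$ or $p_2$. The faces $F_1$ and $F_2$ are right triangles with hypotenuses 02 and 01. Neither hypotenuse lies on the chord 12.

*Suppose both angles at $X$ are right.* Then $G$ is a copy of $F_0$, with legs $q_1,q_2$. For some $\{i,j\}=\{1,2\}$, the piece $G'$ has legs $h,q_i$ and hypotenuse $p_j$. This also holds if $G'$ is a copy of $F_0$, since then $p_j=q_3$ and $h=q_j$.

The split side has length $\sqrt{h^2+q_j^2}$ and consists of one leg of each piece. It is shorter than $h+q_j$. So the common leg has length $h=q_j$, and the split side has length $2q_i$. Thus $h=q_j=\sqrt2\,q_i$, and $T=S$.

*Suppose one angle at $X$ is obtuse.* The obtuse piece is a copy of $F_0$. The other piece has the supplementary angle, so it is a copy of $F_1$ or $F_2$. Its hypotenuse ends at $X$. This hypotenuse is therefore one of the two shorter sides of the obtuse piece, or a proper part of the split side.

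- Let $G$ be the obtuse piece. Then a leg of $G'$ has length $p_1$ or $p_2$. This forces $q_2=p_2$, with $G'$ a copy of $F_2$. Its hypotenuse $p_1$ exceeds $q_1$ and $q_2$, and is as long as the whole split side. This is impossible.
- Let $G'$ be the obtuse piece. Its longest side is $p_1$ or $p_2$. This side cannot be $q_3$, since $q_3$ is a leg of $G$ and would then exceed $h$, $q_1$ and $q_2$. So it is $q_2=p_2$, and the split side is $p_1$. The hypotenuse of $G$ is at least $q_2$, so it is part of the split side, and $G$ is a copy of $F_1$. The rest of the split side has length $p_1-p_2<q_3$, so the common side has length $q_3$. Then both legs $h$ and $q_1$ of $G$ equal $q_3$. Hence $q_2=\sqrt2\,q_1$, and $F_0$ is not obtuse, a contradiction.

### 4.2 The half-turn type

Since $p_3>c$, we have $A_1=A_2>A_3/2$. If $p_j=q_3$ for some $j\in\{1,2\}$, then (10) gives
$$\sin a_j=\frac{A_3}{2A_1}\sin g<\sin g.\tag{12}$$

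**The section $F'$ is not capped.** If $b<\pi/3$, then every face has area greater than $A_3/2$, so there is no cap.

If $b=\pi/3$, a cap must consist of two copies of $F_0$, which must then be right isosceles. This gives $c=w=1$, $p_1=p_3=2$, $p_2=2\sqrt2$ and $\cos^2a_2=\frac17$. So $a_2$ is not rational. As $\sqrt2$ is irrational, (11) fails.

If $b>\pi/3$, then $g<b$, so only 01, 02 and 23 can occur. If 23 occurs, then $F_0$ is equilateral and $A_1/A_3=\sin b/\sin b_1>1$. A cap would then consist of copies of $F_0$. This would make $F_3$ equilateral, hence congruent to $F_0$, which is absurd.

If 23 does not occur, then exactly one edge $0j$ occurs, and $a_j\le g/2$ by (12). Then (12) gives $A_1\ge A_3\sin b$, so $A_1+A_0>A_3$. In a cap, $G$ would be a copy of $F_1$ or $F_2$, and there would be no room for a second piece.

**If an edge $0j$ with $j\in\{1,2\}$ occurs, then $T=S'$.** Let $\{j,k\}=\{1,2\}$. We have $p_j=q_3\ne p_k$. So the isometry from $T_2$ to $T_3$ preserves the side of length $p_k$, and $a_k\le\pi/2$.

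Put $u=w$ if $j=1$, and $u=-w$ if $j=2$. Put $K=c^2+cu-1$ and $L=3c^2-cu-1$. The equation $p_j=2c$ says $h^2=3c^2+2cu-u^2-1$, and it implies
$$p_3^2-q^2=2K,\qquad h^2c-u=(c+u)L,\qquad N^2-4c^2=K(L+2).$$
Lemma 2(i) gives $K\ge0$. Then $a_k\le\pi/2$ and (8) give $L\ge0$. Hence $N\ge2c$, and $\sin a_j\le\sin b$.

Since $a_j\le g$, inequality (12) shows that $a_j$ is acute and differs from $g$. So $a_j\le b$. If $q=q_3$, then (10) also gives $a_j<b_1<b_2$. Thus all occurring angles are at least $a_j$, and $g\ge2a_j$.

Apply Lemma 3 to the path $0,j,k,0'$ in the tetrahedron $T_1\cup T_2$. Its angles are $a_j,2b,a_j$, with sum at most $\pi$. Also $e_1\cdot e_2=e_2\cdot e_3=e_1\cdot e_3-2L$. Hence $L=0$, and $T_1\cup T_2$ is a Hill tetrahedron $H(\alpha)$.

Now $K=4c^2-2\ge0$ and $u=3c-1/c>0$. So $j=1$, and
$$\mathbf a=(\alpha,\pi/2,\pi/3),\qquad b=\pi/2-\alpha,\qquad h^2=3-1/c^2 .$$
For $c^2=\frac12$ this is $S'$.

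Let $c^2>\frac12$, so that $\pi/6<\alpha<\pi/4$. From $p_3^2=9c^2-3$ and $p_2^2=16c^2-4$ we get $q<p_3<p_2$. Also $q<p_1=q_3$. Hence $P_0<P_2<\min(P_1,P_3)$. So only $\Delta_0$ could be used to tile $\Delta_2$, and only $F_0$ to tile $F_2$.

The angle $b$ of $\Delta_2$ lies strictly between $\alpha$ and $\min(2\alpha,\pi/3)$, so it is not a sum of angles of $\Delta_0$. Moreover $A_2/A_0=\cot\alpha<2$. This contradicts Observation 2 and completes the proof of Theorem 4.

## 5 A mirrored third tile yields no new reptiles

We keep the coordinates of Section 4 and assume the conclusion of Theorem 4.

**Theorem 5.** *In this situation $T$ is $H(\pi/4)$, $S$ or $S'$.*

The tiles $T_2$ and $T_3$ leave the gap $\gamma_j=\pi-2a_j\ge0$ at the chord of $F'$ of length $p_j$, for $j=1,2$. In the reflection type we number the vertices so that $\eta_1\ge\eta_2\ge0$. In both types $\gamma_1\ge\gamma_2$, $\gamma_1>0$ and $w\le h^2c_2$. Three tiles meet at the chord 12, so $b\le\pi/3$.

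**Observation 4.** *The following hold.*

*(i) $\gamma_1+\gamma_2<2a_3$ and $a_3<2b$.*

*(ii) In the reflection type, $\eta_1\le b$.*

*(iii) $a_1\le b_1$. In the half-turn type, $q\ge p_1\cos b$.*

*(iv) $b\le\pi/4$ or $b=\pi/3$.*

*Proof.* (i) The first inequality says $\Omega_0>0$. Lemma 2(i) gives $a_1+a_2+2a_3\le\pi+2b$. So $a_3\le b+(\gamma_1+\gamma_2)/4<b+a_3/2$.

(ii) Lemma 2(i) gives $\eta_1+\eta_2\le b+\gamma_2/2$, and (9) gives $\gamma_2/2\le\eta_2$.

(iii) In the reflection type $b_1=\pi/2$. In the half-turn type $|c-w|\le c\max(1,h^2-1)\le c\sec b$. So $p_1^2\cos^2b=1+(c-w)^2\cos^2b\le q^2$, and (10) gives $a_1\le b_1$.

(iv) An angle that occurs at the chord 12 is at least $b$, except possibly $b_1$ in the half-turn type with $q=2c$. In that case $\cot b_1\le h/2<1$. So if $\pi/4<b<\pi/3$, the remaining gap $\pi-3b<\pi/4$ cannot be filled. ∎

### 5.1 The case $b\le\pi/4$

We first show that $\gamma_2=0$. By (9), (10) and Observation 4(i),
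$$\cos a_1+\cos a_2\le2\sin b\sin(a_3/2)<1 .$$
If $\gamma_2\ge a_1$, then $a_1\le\pi/3$ and the left side is at least $\cos a_1+\sin(a_1/2)\ge1$. So $\gamma_2<a_1$. Also $\gamma_2<a_3$.

Hence, if $\gamma_2>0$, only 12 occurs in this gap, and $\gamma_2\ge b$. By (8), $\tan(\gamma_2/2)\le hq_3/(2p_2)$. So $q_3/p_2\ge1-\tan^2(b/2)>\frac12$, which forces $p_2=q_3$. Lemma 2(i) now gives $p_3\ge q_2$. This is false, because $h\le1$ and $w<h^2c_2\le c_1$. Thus $\gamma_2=0$.

**Reflection type.** Now $\eta_2=0$, $a_3\le b$, and $\cos a_1=\sin b\sin a_3\le\frac12$. Equality gives $H(\pi/4)$.

Otherwise $\gamma_1<\pi/3<a_1$ and $\gamma_1<2a_3\le2b$. So only 03 and 12 can occur in $\gamma_1$, and only with angle exactly $\gamma_1$. By (8),
$$p_1\tan(\gamma_1/2)=q_3\tan b=p_3\tan a_3 .$$
Every occurring edge therefore has length $\frac12p_1(1-\tan^2(\gamma_1/2))$. This lies strictly between $p_1/3$ and $p_1/2$, so no column exists.

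**Half-turn type.** Now $w=h^2c$, and (8) and (10) give
$$p_1\tan\frac{\gamma_1}2=q_3\tan b=2p_3\tan\frac{a_3}2,\qquad\sin\frac{\gamma_1}2=2\sin b\sin\frac{a_3}2.\tag{13}$$
Since $p_3\le q$, Lemma 2(i) gives $p_1\ge q_3$. Equality forces $h=1$ and $c^2=\frac12$, which is $S'$. So assume $p_1>q_3$. Then $\gamma_1<2b$ and $(3-h^2)c^2<1$. The latter gives $p_1^2-q^2=h^2(1-(2-h^2)c^2)>0$. Thus 01 is the only edge of length $p_1$.

*Suppose only 01 occurs in $\gamma_1$.* Then $\pi/a_1$ is an integer and $\pi/4<a_1<\pi/2$. So $a_1=\gamma_1=\pi/3$. It follows that $b>\pi/6$ and $4\sin b\sin(a_3/2)=1$. We distinguish three cases at the chord 12.

- If $q=q_3$, then $c^2=\frac13$ and $h^4-11h^2+4=0$. This gives $p_1+p_3<1.9<q+q_3$, contrary to Lemma 2(i).
- If $p_3=q_3\ne q$, then $15h^4-5h^2-4=0$. So $b\approx40.1^\circ$ and $a_3\approx45.7^\circ$. The gap $\pi-3b\approx59.7^\circ$ is not a sum of these angles.
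- Otherwise only 12 occurs there, so $b$ is $\pi/4$ or $\pi/5$. By (11), $a_3$ is rational. But $4\sin^2(a_3/2)$ equals $\frac12$ or $(5+\sqrt5)/10$, and neither is an algebraic integer.

*Suppose another edge occurs in $\gamma_1$.* Its column has at least two entries. By (13), if 03 occurs then $p_3\ge p_1/2$, and if 12 occurs then $q_3\ge(\sqrt2-1)p_1$. Also $q\ge p_1/\sqrt2$. So the column consists of exactly two edges, each of them 03 or 12.

If it contains 12, then $q_3\le p_1/2$. By (13), $\gamma_1<\pi/3<a_1\le b_1$. Since $\gamma_1<2\min(a_3,b)$, every occurring edge then has angle $\gamma_1$. Now (13) gives $q_3<p_1/2$, and $p_3=p_1/2$ if 03 occurs. So the column is too short.

Hence $p_1=2p_3$. By (13), $a_3=\gamma_1<2b$ and $b=\pi/6$. These tetrahedra are halves of Hill tetrahedra and tile space [4], so we turn to a second corner.

We have $p_3=\frac13\sqrt{c^2+3}$. The inequality $p_1+p_3\ge q+q_3$ gives $c^2\le\frac18$, and so $p_3<q<p_1<p_2$. Write $b_1=\pi/2-\varepsilon$. By (10), $0<\varepsilon<a_3/2$. The solid angles satisfy
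$$\Omega_0=a_3/2,\qquad\Omega_3=a_3,\qquad\Omega_2=\pi/6-\varepsilon<\Omega_1 .$$
Apart from $a_3$, all angles of $\Delta_0$ and $\Delta_3$ exceed $\pi/6$. If copies of these triangles tiled $\Delta_2$, then its angle $\pi/6$ would be a multiple of $a_3$. Its area would be a multiple of $a_3/2$, and hence so would $\varepsilon$. This is impossible.

By Observation 2, $F_2$ can therefore be cut into faces. These are copies of $F_0$, since the edge 02 is too long. As $p_3<q$, the side 03 is covered by bases of these isosceles triangles. So $\angle103\ge\angle123$. But
$$\cos\angle103=\frac{3-2c^2}{6+2c^2}>\frac13\ge\frac cq=\cos\angle123,$$
a contradiction.

### 5.2 The case $b=\pi/3$

**Reflection type.** By Observation 4(ii), $\cos a_j\le\frac34$ for $j=1,2$. So $a_j>41^\circ$ and $\gamma_j<98^\circ$. Also $p_3=\sqrt3$ and $2\le p_j\le\sqrt7$.

Suppose an edge of $F_0$ occurs in $\gamma_j$. The rest of its row has total angle at most $\gamma_j-60^\circ$. This is less than $38^\circ$, and less than $\gamma_j/2<a_3$. So the rest of the row is empty, and $\gamma_j$ is $\pi/3$ or $\pi/2$.

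If no edge of $F_0$ occurs, then by Observation 1 all occurring edges have length $p_j$, and hence angle $a_j$. In either case $a_j\in\{\pi/2,\pi/3,\pi/4\}$.

By (9), $\sin^2\eta_j\in\{0,\frac13,\frac23\}$, and so $\cos^2a_3\in\{\frac23,\frac13,\frac19,0\}$. By (11), $a_3$ is rational, so $a_3=\pi/2$. Then $c_1=\sqrt2$ and $c_2=1/\sqrt2$, and $T=S$.

**Half-turn type.** Here
$$p_1^2=(c-w)^2+4,\quad p_2^2=(c+w)^2+4,\quad p_3^2=w^2+3,\quad\cos a_1+\cos a_2=\sqrt3\sin\frac{a_3}2 .$$
Put $Y=4\sin^2(a_3/2)$. If $a_3$ is rational, then $Y$ is an algebraic integer. We rule out three ranges of $\gamma_2$.

*(a) $\gamma_2=0$.* Then $w=3c$, $p_1=2q$, $a_1=b_1$ and $p_3>q$. A row in $\gamma_1$ does not contain $b_2$, and contains $a_3$ at most once. So $ma_1$ or $ma_1+a_3$ is rational for some integer $m\ge2$. Equation (11) reads $2q\otimes a_1+p_3\otimes a_3=0$. Since $2q\ne mp_3$, both $a_1$ and $a_3$ are rational.

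Now $3Y=4\cos^2a_1$, so all conjugates of $Y$ lie in $(0,\frac43]$. The algebraic integer $Y-1$ thus has norm of absolute value less than 1, and must be zero. But (10) gives $Y=4c^2/(4c^2+1)<1$.

*(b) $0<\gamma_2<\pi/3$.* The angles $a_2$, $a_3$ and $b$ exceed $\gamma_2$. So do $b_1$ and $b_2$, because $0<\Omega_2=b_1-\gamma_2/2-\pi/6$. Thus only 01 occurs in $\gamma_2$. Since $p_1<p_2<p_1+q_3<3p_1$, we get $p_2=2p_1$. By (10), $2\sin a_1=\sin a_2>\sqrt3/2$. So $a_1>25^\circ$, and $\gamma_2$ is $a_1$ or $2a_1$.

If $\gamma_2=a_1$, then $a_1+2a_2=\pi$, so (11) makes $a_3$ rational. But $\cos a_1=\frac78$ and $\cos a_2=\frac14$, so $Y=\frac{27}{16}$.

If $\gamma_2=2a_1$, then $\cot a_1=2$ and $\cot a_2=\frac12$. By (8), $w=c=\sqrt3$. Then $p_1+p_3=2+\sqrt6<q+q_3$, contrary to Lemma 2(i).

*(c) $\gamma_2\ge\pi/3$.* By (8), this means $c(c-w)\ge\frac12$. In particular, $w<c$ and $c^2>\frac12$. As $p_1+p_3$ is convex in $w\in[0,c]$, it is at most $2+\sqrt{c^2+3}$. Lemma 2(i) then gives $c<1.3$. Also $p_1^2-p_3^2=c^2-2cw+1\ge2-c^2>0$. It follows that
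$$q<q_3,\qquad q<p_3<p_1<p_2<2q .$$
By Observation 1, only $0j$ and 12 can occur in $\gamma_j$. So $ma_j\in\{\pi/3,2\pi/3,\pi\}$ for some integer $m\ge2$ that depends on $j$.

By (8), $\cot a_2<1$ and $\cot a_1<\sqrt3$. Since $a_1<a_2\le\pi/3$, we get $a_2=\pi/3$ and $a_1\in\{\pi/4,\pi/5,2\pi/9\}$. By (11), $a_3$ is rational. But $Y=(1+2\cos a_1)^2/3$ has norm $\frac19$, $\frac19$ and $\frac13$ in these three cases, so it is not an algebraic integer.

This completes the proof of Theorem 5.

Theorems 3, 4 and 5 show that every reptile tetrahedron is a Hill tetrahedron, $S$ or $S'$. The converse was recalled in Section 1.1. This proves Theorem 1, and with it Theorem 2. ∎

## 6 Topics for further research

**Problem 1.** *Is every gentile tetrahedron a reptile?*

*Related facts.* Haverkort [7] also conjectured that no acute tetrahedron is a gentile, and even that every gentile tetrahedron has a right dihedral angle. We have not proved these two conjectures. By Theorem 2, a positive answer would imply both. Our argument needs tiles of equal size from the start, since smaller tiles could cap the section $F_0$.

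**Problem 2.** *Which simplices of dimension at least four are reptiles? Can one of them be acute?*

*Related facts.* Hill's construction works in every dimension, and further examples are described in [11]. The sharpest corner still holds a single tile. We do not know a substitute for Lemma 1 that would determine the second tile.

**Problem 3.** *Which of $H(\alpha)$, $S$ and $S'$ carry a face-continuous space-filling curve based on reptilings, in the sense of [5]?*

*Related facts.* By Theorem 1, no other tetrahedra need to be considered. However, we have classified the shapes and not their reptilings. Already for triangles, special side ratios allow additional reptilings [5].
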